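\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\R{{\mathbf R}}
\newcommand\Z{{\mathbf Z}}
\newcommand\hyp{{\mathbf H}}
\newcommand\T{{\mathcal T}}
\newcommand\bdy{\partial}
\newcommand\from{\colon}
\newcommand\e{\epsilon}
\newcommand\wt[1]{\widetilde{#1}}
\newcommand\solv{\textsc{solv}}

\title{Quasi-isometric rigidity of ending laminations\\ and degenerate Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a quasisymmetric map of the circle which carries the lift of one ending
lamination to the lift of another is induced by a commensuration of surface groups. It
follows that every quasi-isometry between convex hulls of singly degenerate Kleinian
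groups is close to a commensuration, and that the quasisymmetry type of the limit set
determines the ending lamination up to finite covers. No bounded geometry hypothesis is
needed. We also remove the periodicity hypothesis from the Farb--Mosher rigidity theorem
for singular \solv\ spaces, with a proof that avoids hyperbolic 3-manifolds, as requested
by Mosher.
\end{abstract}

The rigidity theorems of Gromov's program mostly concern lattices. This paper proves one
for geometrically infinite Kleinian groups. Let $G$ be a Kleinian group without parabolics
that is isomorphic to the fundamental group of a closed oriented surface. It is
\emph{singly degenerate} if exactly one of the two ends of $\hyp^3/G$ is geometrically
infinite. That end has an ending lamination. Two laminations are \emph{commensurable} if
their preimages in some finite covers are matched by a homeomorphism of those covers.

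\begin{theorem}
\label{ThmMain}
Let $G,G'$ be singly degenerate groups, and let $C,C'$ be the convex hulls of their limit
sets. Every quasi-isometry $C\to C'$ is a bounded distance from a bi-Lipschitz
homeomorphism of $\hyp^3$ that conjugates a finite index subgroup of $G$ onto a finite
index subgroup of $G'$. The spaces $C$ and $C'$ are quasi-isometric if and only if the
ending laminations are commensurable.
\end{theorem}

A uniform version appears below as Theorem~\ref{ThmQuant}. Theorem~\ref{ThmEnds} treats
the degenerate ends of more general Kleinian groups.

The hull of a quasi-Fuchsian group is quasi-isometric to $\hyp^2$, and that of a doubly
degenerate group is $\hyp^3$. So Theorem~\ref{ThmMain} completes the quasi-isometric
classification of hulls of closed surface groups without parabolics. In the singly
degenerate case there are continuum many classes, since there are only countably many
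commensurations. The theorem can also be read on the sphere.

\begin{corollary}
\label{CorLimit}
Every quasisymmetric homeomorphism between the limit sets of singly degenerate groups
$G,G'$ is the restriction of a quasiconformal homeomorphism of $S^2$ that conjugates a
finite index subgroup of $G$ onto a finite index subgroup of~$G'$.
\end{corollary}

Both statements come from a theorem about the hyperbolic plane. Given Fuchsian lattices
$\Gamma,\Gamma'$, call a homeomorphism $h$ of $S^1$ a \emph{commensuration} if
$h\Gamma h^{-1}\cap\Gamma'$ has finite index in both $h\Gamma h^{-1}$ and $\Gamma'$.

\begin{theorem}
\label{ThmLam}
Let $\lambda,\lambda'$ be the lifts to $\hyp^2$ of ending laminations on finite area
surfaces $\hyp^2/\Gamma$ and $\hyp^2/\Gamma'$. Every quasisymmetric homeomorphism $h$ of
$S^1$ with $h(\lambda)=\lambda'$ is a commensuration.
\end{theorem}

Our starting point is the dynamical half of the Mosher--Whyte rigidity theorem for
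once-punctured mapping class groups \cite{Mosher:homology}. It rests on a theorem of Farb
and Mosher \cite{FarbMosher} about the singular \solv\ space $\Sigma_\gamma$ over a
\emph{periodic} Teichm\"uller geodesic $\gamma$. That theorem uses both invariant
laminations of a pseudo-Anosov map, and its proof needs Thurston's hyperbolization theorem
and Schwartz' pattern rigidity theorem. Mosher asks in \cite{Mosher:homology} for a proof
using only the dynamics on the surface. Theorem~\ref{ThmLam} needs one lamination and no
periodicity, and its proof uses only plane hyperbolic geometry. The same argument gives:

\begin{theorem}
\label{ThmSolv}
Let $\gamma,\gamma'$ be cobounded geodesics in the Teichm\"uller spaces of closed surfaces
of genus at least $2$. Every fiber respecting quasi-isometry
$\Sigma_\gamma\to\Sigma_{\gamma'}$ is a bounded distance from an isometry that conjugates
a finite index subgroup of one surface group into the other.
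\end{theorem}

We do not treat Kleinian groups with parabolics or with compressible boundary, and we do
not compute the full quasi-isometry group of~$C$. The method uses the cyclic order on
$S^1$ throughout, so it says nothing about laminations on free groups.

\paragraph{Contents:}
\begin{enumerate}
\item Earlier results, and the techniques used here.
\item Quasisymmetric maps that preserve a lamination: Theorem~\ref{ThmLam}.
\item Convex hulls and degenerate ends: Theorem~\ref{ThmMain} and
Corollary~\ref{CorLimit}.
\item Dynamics in Teichm\"uller space: Theorem~\ref{ThmSolv}.
\end{enumerate}

\section{Survey of results and techniques}

\paragraph{Example: lattices.} The space $\hyp^n$ has a great many quasi-isometries, but
few of them respect a given pattern of subsets. Schwartz proved that for $n\ge3$ a
quasi-isometry is close to a commensuration if it respects the horoballs of a noncocompact
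lattice \cite{Schwartz:RankOne}, or the lifts of finitely many closed geodesics in a closed
manifold \cite{Schwartz:Symmetric}. The proofs differentiate the boundary map, which is not
possible for quasisymmetric maps of the circle.

\paragraph{Example: geometrically finite groups.} Frigerio \cite{Frigerio} proved
quasi-isometric rigidity for hyperbolic manifolds with totally geodesic boundary, and Bonk,
Kleiner and Merenkov \cite{BKM} proved quasisymmetric rigidity of Schottky sets of measure
zero. See \cite{HaissinskyLuo} for recent work on the quasisymmetric classification of
limit sets. The groups of Theorem~\ref{ThmMain} differ from these examples in two ways.
They are not cocompact on their hulls, and as abstract groups they are all quasi-isometric
to each other.

\paragraph{Example: degenerate groups.} Leininger, Long and Reid \cite{LLR} and Mj
\cite{Mj:commensurators} proved discreteness theorems for commensurators of degenerate
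groups. These concern M\"obius symmetries of the limit set. We know of no earlier rigidity
theorem for its quasisymmetric maps.

\paragraph{Example: surface group extensions.} The fiber respecting quasi-isometries of an
extension of a surface group were computed in \cite{FarbMosher} for Schottky monodromy and
in \cite{Mosher:fiber} for irreducible monodromy. In both cases the monodromy supplies a
pseudo-Anosov element, and with it a periodic pair of laminations. For lattice Veech groups
there is also an argument by flat geometry \cite{DDLS}.

\paragraph{Technique: discreteness.} Suppose that the maps with given quasi-isometry
constants that respect a pattern form a discrete set. Modulo the target group this set is
also compact, hence finite, and so each such map is a commensuration. This pigeonhole
argument is standard, and all the work lies in proving discreteness.

\paragraph{Technique: thin strips.} A pair of transverse foliations has a rigid
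combinatorial structure, given by its maximal rectangles; this is the Agol--Gu\'eritaud
construction of veering triangulations \cite{Gueritaud}. That construction suggested our
argument. We have only one lamination, and distance along the leaves takes the place of the
second. A quasi-isometry preserves the order of points along a leaf only up to a bounded
error. But the places where a thin strip of leaves splits are very far apart, so the error
does no harm.

\section{Quasisymmetric maps that preserve a lamination}

\subsection{Laminations}

Let $S=\hyp^2/\Gamma$ be a complete oriented hyperbolic surface of finite area. An
\emph{ending lamination} on $S$ is a compact geodesic lamination in which every leaf is
dense, and whose complementary regions are ideal polygons or once-punctured ideal polygons.
Let $\lambda$ be its lift to $\hyp^2$, regarded as a closed set of geodesics. The
components of the complement of its leaves are the \emph{gaps}. We use the following
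standard facts; see \cite{CassonBleiler}.
\begin{description}
\item[(L1)] No leaf is isolated in $\lambda$, and the sides of gaps are dense in $\lambda$.
\item[(L2)] The sides of a gap form a finite cycle or a bi-infinite sequence, and
consecutive sides share an ideal vertex.
\item[(L3)] No three leaves have a common endpoint. Two leaves with a common endpoint are
consecutive sides of a gap.
\end{description}

A \emph{symmetry} of $\lambda$ is an orientation preserving homeomorphism $g$ of $S^1$ with
$g(\lambda)=\lambda$. We say that $g$ \emph{fixes} a leaf if it fixes both endpoints. By
(L3), if $g$ fixes a leaf then it fixes every leaf asymptotic to it.

A leaf is \emph{between} the leaves $\ell$ and $u$ if it separates them or equals one of
them. The leaves between $\ell$ and $u$ form a compact, linearly ordered set. Any two of
them are at distance at most $d(\ell,u)$.

Given an oriented geodesic $\ell$ with an arc length coordinate, let
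$t_\ell\from S^1\to[-\infty,+\infty]$ be the coordinate of the orthogonal projection to
$\ell$. If $\ell\ne u$ are leaves, the \emph{shadow} of $u$ on $\ell$ is the interval
bounded by the values of $t_\ell$ at the endpoints of $u$. Its length $L$ satisfies
$$\sinh(L/2)\,\sinh d(\ell,u)=1 ,$$
so $L=\infty$ exactly when the leaves are asymptotic. If two leaves on the same side of
$\ell$ have shadows whose interiors meet, then the shadows are nested, and the leaf with
the larger shadow separates the other one from~$\ell$.

\subsection{Quasisymmetric maps}

We call a homeomorphism $h$ of $S^1$ \emph{$K$-quasisymmetric} if it is the boundary map of
a $K$-bi-Lipschitz homeomorphism $\hat h$ of $\hyp^2$. It may reverse orientation. Every
quasisymmetric map in the usual sense, equivalently the boundary map of any quasi-isometry
of $\hyp^2$, has this property, with $K$ depending only on the given constants
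\cite{DouadyEarle}. The condition is unchanged by inversion and by composition with
isometries. Two further properties follow from the Arzel\`a--Ascoli theorem and the Morse
lemma.
\begin{description}
\item[(Q1)] If the $h_n$ are $K$-quasisymmetric and the $\hat h_n$ move some point a
bounded distance, then a subsequence converges uniformly to a homeomorphism of~$S^1$.
\item[(Q2)] There is $c=c(K)$ with the following property. Let $\ell$ be an oriented
geodesic, and let $\xi,\eta\in S^1$ be different from its endpoints. Then $\hat h$ takes the
projection of $\xi$ on $\ell$ to within $c$ of the projection of $h\xi$ on $h\ell$.
Moreover
\begin{gather*}
|t_{h\ell}(h\xi)-t_{h\ell}(h\eta)|\le K\,|t_\ell(\xi)-t_\ell(\eta)|+c ,\\
t_\ell(\xi)\ge t_\ell(\eta)\ \Longrightarrow\ t_{h\ell}(h\xi)\ge t_{h\ell}(h\eta)-c .
\end{gather*}
\end{description}

\subsection{Local rigidity}

The heart of the paper is the following statement.

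\begin{proposition}
\label{PropLocal}
For each $K$ there exists $\e>0$ with the following property. If a $K$-quasisymmetric
symmetry $g$ of $\lambda$ fixes two leaves $\ell,u$ with $0<d(\ell,u)\le\e$, then $g$ is
the identity.
\end{proposition}

We begin with two remarks about limits.

\begin{lemma}
\label{LemGap}
Let $a,b$ be consecutive sides of a gap $P$. Let $g_n$ be symmetries that move the three
endpoints of $a$ and $b$ by amounts tending to zero. Then $g_n$ fixes $a$ and $b$ for large
$n$.
\end{lemma}

\begin{proof}
By (L3), the images of the three points are vertices of a gap $P_n$. For large $n$ the open
ideal triangle that they span meets the open triangle spanned by the original points, so
$P_n=P$. By (L2), each vertex of $P$ is isolated in the set of vertices of~$P$.
\end{proof}

\begin{lemma}
\label{LemLimit}
Let $\ell_n,u_n$ be leaves with $0<d(\ell_n,u_n)\to0$. Orient $\ell_n$, and let
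$x_n\in\ell_n$ be the forward end of the shadow of $u_n$. After applying elements of
$\Gamma$ and passing to a subsequence, $x_n$ converges, and $\ell_n,u_n$ converge to
distinct leaves $a,b$ with the same backward endpoint.
\end{lemma}

\begin{proof}
The lamination on $S$ is compact, so we can arrange that $x_n\to x$ and $\ell_n\to a$. The
forward endpoint of $u_n$ projects to $x_n$. It therefore subconverges to a point that
projects to $x$, and this is not an endpoint of $a$. The length of the shadow tends to
infinity, so the other endpoint of $u_n$ converges to the backward endpoint of~$a$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropLocal}]
Throughout, $g$ denotes a $K$-quasisymmetric symmetry. We show that $g$ fixes the leaves
between $\ell$ and $u$, then some leaves beyond $\ell$, and then all leaves.

\paragraph{Step 1: Between two fixed leaves.} \emph{There exists $\e_1>0$ such that, if $g$
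fixes $\ell$ and $u$ and $d(\ell,u)\le\e_1$, then $g$ fixes every leaf between them.}

First we claim that if $\e_1$ is small enough and $0<d(\ell,u)\le\e_1$, then $g$ fixes at
least one leaf that separates $\ell$ from $u$. Otherwise there are counterexamples
$g_n,\ell_n,u_n$ with $0<d(\ell_n,u_n)\to0$. Apply Lemma~\ref{LemLimit}, conjugating $g_n$
by the elements of $\Gamma$ used there. The limits $a,b$ are consecutive sides of a gap
$P$.

The map $g_n$ fixes the endpoints of $\ell_n$ and $u_n$. By (Q2) its extension moves $x_n$
a bounded distance, so by (Q1) the $g_n$ are equicontinuous. Each endpoint of $a$ and $b$
is a limit of fixed points of the $g_n$. Hence Lemma~\ref{LemGap} applies, and $g_n$ fixes
$a$ and $b$ for large $n$.

The leaf $\ell_n$ is disjoint from $P$ and converges to $a$. So for large $n$ it lies in
the closed half-plane behind $a$, as seen from $P$. Likewise $u_n$ lies in the closed
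half-plane behind $b$. Thus $a$ and $b$ are between $\ell_n$ and $u_n$. Since $\ell_n$ and
$u_n$ are not asymptotic, one of $a,b$ separates them. This contradiction proves the claim.

Now suppose that some leaf $v$ between $\ell$ and $u$ is not fixed. The fixed leaves form a
closed set. Among the leaves between $\ell$ and $u$, let $\ell_1$ and $u_1$ be the fixed
ones nearest to $v$ on its two sides. They are not asymptotic, by (L3), because $v$
separates them. Also $d(\ell_1,u_1)\le\e_1$. The claim gives a fixed leaf separating
$\ell_1$ from $u_1$, contrary to their choice.

\paragraph{Step 2: Beyond a fixed leaf.} \emph{There exists $\e\in(0,\e_1]$ with the
following property. Suppose that $g$ fixes $\ell$ and $u$, and that $0<d(\ell,u)\le\e$. Let
$[p,q]$ be the shadow of $u$ on $\ell$. Then $g$ fixes every leaf whose shadow on $\ell$
contains $[p,q]$.}

For leaves on the same side of $\ell$ as $u$, this is Step~1. Let $\mathcal R$ be the set
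of leaves on the other side whose shadows contain $[p,q]$. Let $c=c(K)$ be as in (Q2). We
choose $\e$ so that $q-p>2c$, and so that the following holds for all pairs of leaves
$\ell,u$ with $0<d(\ell,u)\le\e$:
\begin{itemize}
\item[$(*)$] If a leaf $w$ lies on the side of $\ell$ opposite to $u$, and its shadow
contains $[p+c,q-c]$, then its shadow contains $[p,q]$.
\end{itemize}
Suppose that no such $\e$ exists. After reversing orientations if necessary, we obtain
$\ell_n,u_n,w_n$ with $d(\ell_n,u_n)\to0$ such that the shadow of $w_n$ begins at or before
$p_n+c$ and ends in $[q_n-c,q_n)$. Apply Lemma~\ref{LemLimit} to $\ell_n,u_n$, obtaining
limits $a,b$. A subsequence of the $w_n$ converges to a leaf different from $a$, with the
same backward endpoint as $a$, and lying on the side of $a$ opposite to $b$. This
contradicts (L3), and so $(*)$ can be arranged.

Let $w\in\mathcal R$. The map $g$ fixes the endpoints of $u$, whose coordinates are $p$ and
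$q$. Compare them with the endpoints of $w$ using the last assertion of (Q2). This shows
that the shadow of $gw$ contains $[p+c,q-c]$. Since $g$ preserves each side of $\ell$,
property $(*)$ gives $gw\in\mathcal R$. The same applies to $g^{-1}$, so
$g\mathcal R=\mathcal R$.

The set $\mathcal R\cup\{\ell\}$ is compact and linearly ordered by separation, and $g$
preserves the order. So if $\mathcal R$ is not empty, $g$ fixes its member $w_0$ farthest
from $\ell$. The shadow of $w_0$ contains $[p,q]$, so $d(\ell,w_0)\le\e_1$. By Step~1, $g$
fixes every leaf of $\mathcal R$.

\paragraph{Step 3: All leaves.} Say that a leaf $\ell$ is \emph{anchored} if $g$ fixes both
$\ell$ and some leaf $u$ with $0<d(\ell,u)\le\e$. By hypothesis an anchored leaf exists.
Every leaf close enough to an anchored leaf $\ell$ has a shadow containing that of $u$, and
so it is fixed by Step~2. Conversely, if all leaves near $\ell$ are fixed, then $\ell$ is
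anchored, by (L1) and (L3). So the set $U$ of anchored leaves is the interior, in
$\lambda$, of the set of fixed leaves.

The set $U$ is also closed. For if distinct leaves $\ell_n\in U$ converge to $\ell$, then
$\ell$ is fixed, and for large $n$ it is anchored by $\ell_n$.

Next let $\ell\in U$, and let $\ell'$ be a leaf asymptotic to $\ell$. Then $\ell'$ is
fixed. Choose distinct fixed leaves $u_n\to\ell$. We have $d(u_n,\ell')\to0$, and by (L3)
this distance is positive for large $n$. So $\ell'\in U$. By (L2), either all the sides of
a gap belong to $U$ or none does.

Define a function on $\hyp^2$ that equals $1$ on the leaves of $U$ and on the gaps whose
sides are in $U$, and equals $0$ elsewhere. It is locally constant. Indeed, a point close
to a given point of a leaf $\ell$ lies on a leaf close to $\ell$, or in a gap having a side
close to $\ell$. Since $\hyp^2$ is connected, $U=\lambda$. The endpoints of leaves are
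dense in $S^1$, so $g$ is the identity.
\end{proof}

\begin{corollary}
\label{CorDiscrete}
Let $g_n$ be $K$-quasisymmetric homeomorphisms that preserve $\lambda$ and converge
uniformly to the identity. Then $g_n$ is the identity for large $n$.
\end{corollary}

\begin{proof}
For large $n$ the map $g_n$ preserves orientation. By (L1) and (L3) there are sides of gaps
$\ell,u$ with $0<d(\ell,u)\le\e$. By Lemma~\ref{LemGap}, $g_n$ fixes both for large $n$.
Apply Proposition~\ref{PropLocal}.
\end{proof}

\subsection{Proof of Theorem \ref{ThmLam}}

We prove a more precise statement.

\begin{theorem}
\label{ThmFinite}
For each $K$, the $K$-quasisymmetric maps carrying $\lambda$ to $\lambda'$ form finitely
many cosets $\Gamma'h$. Each of these maps is a commensuration.
\end{theorem}

\begin{proof}
Suppose that $h_1,h_2,\ldots$ lie in distinct cosets. Fix a point $x$ on a leaf of
$\lambda$. By (Q2), the points $\hat h_n(x)$ lie a bounded distance from leaves of
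$\lambda'$. The lamination on $\hyp^2/\Gamma'$ is compact, so we may choose the coset
representatives so that $\hat h_n(x)$ is bounded. By (Q1) we may assume that $h_n$
converges uniformly to a homeomorphism. The maps $h_n^{-1}h_{n+1}$ are
$K^2$-quasisymmetric, preserve $\lambda$, and converge to the identity. This contradicts
Corollary~\ref{CorDiscrete}.

The group $\Gamma$ acts on this finite set of cosets by right multiplication. The
stabilizer of $\Gamma'h$ is $\Gamma\cap h^{-1}\Gamma'h$, which therefore has finite index
in $\Gamma$. Applying this to $h^{-1}$ shows that it has finite index in $h^{-1}\Gamma'h$
as well.
\end{proof}

\paragraph{Remark: the lamination must fill.} Suppose that some simple closed geodesic does
not cross a given geodesic lamination transversely. Choose one lift of that geodesic, and
let $\delta\in\Gamma$ generate its stabilizer. Let $g$ be the map of $S^1$ that equals
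$\delta$ on one side of the lift and the identity on the other. Then $g$ is quasisymmetric
and preserves the lifted lamination.

However, $g$ is not a commensuration. If it were, it would conjugate some hyperbolic
$\beta\in\Gamma$, with both fixed points inside the interval where $g$ is the identity, to
a M\"obius map. That map agrees with $\beta$ on an open set, so $g$ commutes with $\beta$.
This forces $g$ to be the identity.

\section{Convex hulls and degenerate ends}

\subsection{Background}

In this section $G$ is a finitely generated, torsion free, one-ended Kleinian group without
parabolics, whose limit set $L$ is not all of $S^2$. Singly degenerate groups are examples.
We replace the convex hull by its closed $1$-neighborhood, and from now on call that $C$.
It is convex, it has nonempty interior, and its Gromov boundary is $L$. We use three
results from the theory of Kleinian groups.

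\begin{description}
\item[Tameness.] The surface $\bdy C/G$ is compact and nonempty, by Ahlfors' finiteness
theorem. By Bonahon \cite{Bonahon}, $C/G$ is the union of a compact submanifold $W$
containing $\bdy C/G$ and finitely many \emph{degenerate ends}
$E\approx S_E\times[0,\infty)$, attached along closed incompressible surfaces. Each
$\pi_1S_E$ is a singly degenerate group, and $E$ has an ending lamination on $S_E$.

\item[Cannon--Thurston maps.] Let $H$ be a singly degenerate group, with lifted ending
lamination $\lambda$. By Mj \cite{Mj:CT,Mj:EL}, an orbit map $H\to\hyp^3$ extends
continuously to a surjection $\iota$ from $\bdy H=S^1$ to the limit set of $H$. Two
distinct points have the same image if and only if they are the endpoints of a leaf of
$\lambda$ or are vertices of the same gap.

\item[The ending lamination theorem.] Suppose that an isomorphism of singly degenerate
groups matches their ending laminations. Then it is induced by a bi-Lipschitz homeomorphism
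of $\hyp^3$. Indeed, after a reflection and a quasiconformal deformation of the conformal
boundary, the two manifolds have the same end invariants, so they are isometric by Brock,
Canary and Minsky \cite{BCM}. A quasiconformal deformation is induced by an equivariant
bi-Lipschitz map \cite[Chapter 2]{McMullen}.
\end{description}

Let $G'$ be a second such group, with associated objects $L',C',W'$. Fix a quasi-isometry
$f\from C\to C'$ with coarse inverse $\bar f$. By convexity we can move $f$ and $\bar f$ a
bounded distance so that they are continuous and take values in the interiors of $C'$
and~$C$.

\subsection{The boundary of the hull is coarsely preserved}

\begin{lemma}
\label{LemBoundary}
The Hausdorff distance between $f(\bdy C)$ and $\bdy C'$ is bounded in terms of the
quasi-isometry constants.
\end{lemma}

\begin{proof}
By symmetry it suffices to bound the distance from $x=\bar f(y)$ to $\bdy C$, for
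$y\in\bdy C'$. Suppose that $C$ contains the closed ball $B(x,R)$, and let $\Sigma$ be its
boundary sphere. Then $f(\Sigma)$ lies in
$$V=\{z\in\operatorname{int}C' \mid d(y,z)\ge r\},$$
where $r\to\infty$ as $R\to\infty$, at a rate depending only on the constants.

Moving along geodesics toward $y$ deformation retracts $V$ onto the intersection of
$\operatorname{int}C'$ with the sphere of radius $r$ about $y$. This is an open subset of
that sphere. It is a proper subset, because $C'$ has a support plane at $y$. So $H_2(V)=0$,
and the cycle $f(\Sigma)$ bounds in $V$.

If $R$ is large then $\bar f(V)$ misses $x$, so $\bar ff(\Sigma)$ bounds in
$\hyp^3-\{x\}$. Also, if $R$ is large, the geodesic homotopy from $\Sigma$ to
$\bar ff(\Sigma)$ misses $x$. But $\Sigma$ does not bound in $\hyp^3-\{x\}$. So $R$ is
bounded.
\end{proof}

\subsection{Degenerate ends are coarsely preserved}

A \emph{lifted end} is a component $\wt E$ of the preimage in $C$ of a degenerate end. Its
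stabilizer $H$ is a singly degenerate group, which acts cocompactly on the frontier
$\bdy\wt E$. The circle $\bdy H$ carries the lifted ending lamination of~$E$.

\begin{theorem}
\label{ThmEnds}
The quasi-isometry $f$ induces a bijection $\wt E\mapsto\wt E'$ between the lifted ends of
$C$ and those of $C'$, such that $f(\wt E)$ is at finite Hausdorff distance from $\wt E'$.
On $\bdy\wt E$ it induces a quasi-isometry of stabilizers $H\to H'$. The boundary map
$h\from\bdy H\to\bdy H'$ is a commensuration, and it carries one lifted ending lamination
to the other.
\end{theorem}

In particular, the quasi-isometry type of $C$ determines the commensurability classes of
all the ending laminations of~$G$.

\begin{proof}
\textbf{Step 1: Ends.} Let $\wt W\subset C$ and $\wt W'\subset C'$ be the preimages of $W$
and $W'$. They are at finite Hausdorff distance from $\bdy C$ and $\bdy C'$ respectively.
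By Lemma~\ref{LemBoundary}, $f(\wt W)$ is at finite Hausdorff distance from $\wt W'$.

Let $\wt E_r\subset\wt E$ be the preimage of $S_E\times[r,\infty)$. It is connected, it is
at finite Hausdorff distance from $\wt E$, and its distance from $\wt W$ tends to infinity
with $r$. So for large $r$ the connected set $f(\wt E_r)$ misses $\wt W'$, and it lies in a
single lifted end $\wt E'$. The same applies to $\bar f$. Since $\bar ff$ and $f\bar f$ are
close to the identity, the two assignments are inverse to each other. It follows that
$f(\wt E)$ is at finite Hausdorff distance from $\wt E'$.

A point of $C'$ that is close to both $\wt E'$ and $\wt W'$ is close to $\bdy\wt E'$. Hence
$f(\bdy\wt E)$ lies in a bounded neighborhood of $\bdy\wt E'$, and by symmetry these two
sets are at finite Hausdorff distance.

\textbf{Step 2: Laminations.} Choose base points $o\in\bdy\wt E$ and $o'\in\bdy\wt E'$. By
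Step~1 there is a map $\phi\from H\to H'$ such that $d(f(\beta o),\phi(\beta)o')$ is
bounded for $\beta\in H$. Orbit maps are Lipschitz and uniformly proper. So $\phi$ is a
coarse equivalence between finitely generated groups, and hence a quasi-isometry. Its
boundary map $h$ is quasisymmetric, once $H$ and $H'$ are realized as Fuchsian groups.

Let $\bdy f\from L\to L'$ be the boundary homeomorphism of $f$. By continuity of the
Cannon--Thurston maps,
\begin{equation}
\label{EqCT}
\bdy f\circ\iota=\iota'\circ h .
\end{equation}
So $h$ carries the fibers of $\iota$ onto the fibers of $\iota'$. The leaves of the lifted
ending lamination are exactly the pairs of distinct points that lie in one fiber and are
cyclically consecutive in it. Therefore $h$ carries one lamination onto the other. By
Theorem~\ref{ThmLam}, it is a commensuration.
\end{proof}

\subsection{Proof of Theorem \ref{ThmMain}}

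Call a bi-Lipschitz homeomorphism of $\hyp^3$ \emph{virtually equivariant} if it conjugates
a finite index subgroup of $G$ onto a finite index subgroup of $G'$. Here is the uniform
version of the first assertion of Theorem~\ref{ThmMain}.

\begin{theorem}
\label{ThmQuant}
Let $G,G'$ be singly degenerate. For each choice of quasi-isometry constants there are a
number $A$ and finitely many virtually equivariant maps $F_1,\ldots,F_m$ with the following
property. Each quasi-isometry $f\from C\to C'$ with these constants satisfies
$$\sup_{x\in C}d\bigl(f(x),\beta'F_i(x)\bigr)\le A$$
for some $i$ and some $\beta'\in G'$.
\end{theorem}

\begin{proof}
There is a single lifted end on each side, with stabilizers $G$ and $G'$. The frontier of
this end is at finite Hausdorff distance from the boundary of the hull. So by
Lemma~\ref{LemBoundary}, the map $h$ of Theorem~\ref{ThmEnds} is $K$-quasisymmetric, where
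$K$ depends only on $G$, $G'$ and the given constants. By Theorem~\ref{ThmFinite},
$h=\beta'h_i$ for some $\beta'\in G'$ and some member $h_i$ of a fixed finite list of
commensurations that match the laminations.

Each $h_i$ is the boundary map of an isomorphism between finite index subgroups of $G$ and
$G'$. These subgroups are singly degenerate, with the same lifted laminations as $G$ and
$G'$. By the ending lamination theorem, the isomorphism is induced by a bi-Lipschitz map
$F_i$. Equivariance gives $\bdy F_i\circ\iota=\iota'\circ h_i$. Comparing with
\eqref{EqCT}, we see that $f$ and $\beta'F_i$ have the same boundary values on~$L$.

Every point of $C$ is uniformly close to a geodesic with endpoints in $L$. Since $L$ is
connected, every point of such a geodesic is the projection of a third point of $L$. By the
Morse lemma, the image of this projection under a quasi-isometric embedding is determined,
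up to a uniform error, by the images of the three ideal points. This gives the bound $A$.
\end{proof}

If $C$ and $C'$ are quasi-isometric, then the ending laminations are commensurable by
Theorem~\ref{ThmEnds}. Conversely, if they are commensurable, the ending lamination theorem
gives a virtually equivariant map. It takes $L$ to $L'$, so by the Morse lemma it takes $C$
to within finite Hausdorff distance of $C'$. This completes the proof of
Theorem~\ref{ThmMain}.

\begin{proof}[Proof of Corollary~\ref{CorLimit}]
The limit sets are compact and connected. So a quasisymmetric homeomorphism between them is
the boundary map of a quasi-isometry between their convex hulls
\cite{Paulin,BonkSchramm}. Apply Theorem~\ref{ThmMain}, and recall that a bi-Lipschitz
homeomorphism of $\hyp^3$ extends quasiconformally to $S^2$.
\end{proof}

\section{Dynamics in Teichm\"uller space}

Let $S,S'$ be closed surfaces of genus at least $2$, with fundamental groups
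$\Gamma,\Gamma'$. Each point $X\in\T(S)$ identifies $\bdy\Gamma$ with $\bdy\hyp^2$. So it
makes sense to say that a homeomorphism $\bdy\Gamma\to\bdy\Gamma'$ is $K$-quasisymmetric
from $X\in\T(S)$ to $X'\in\T(S')$.

\subsection{Sequences that tend to an ending lamination}

Say that a sequence $X_0,X_1,\ldots$ in $\T(S)$ \emph{tends to} an ending lamination
$\Lambda$ if there are simple closed curves $\alpha_n$, of uniformly bounded $X_n$-length,
whose geodesic representatives on $X_0$ converge in the Hausdorff topology to a lamination
containing $\Lambda$.

\begin{theorem}
\label{ThmSequence}
Suppose that $X_n\in\T(S)$ tends to an ending lamination. Let $X_n'\in\T(S')$ be any
sequence. If $h\from\bdy\Gamma\to\bdy\Gamma'$ is $K$-quasisymmetric from $X_n$ to $X_n'$
for all $n$, then $h$ is a commensuration.
\end{theorem}

\begin{proof}
Let $\lambda$ be the lift of the ending lamination, and let $B$ bound the lengths of the
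$\alpha_n$.

\paragraph{Step 1: The lamination is preserved.} Let $g$ be a homeomorphism of $\bdy\Gamma$
that is $K^2$-quasisymmetric from $X_n$ to $X_n$ for every $n$. We show that
$g(\lambda)=\lambda$.

Suppose that $\ell\in\lambda$, and that $g\ell$ crosses a leaf of $\lambda$. By (L1) we can
choose $\xi,\eta$ on one side of $\ell$ so that the open arc from $g\xi$ to $g\eta$, on the
corresponding side of $g\ell$, contains endpoints of infinitely many leaves that cross
$g\ell$. Choose lifts $\ell_n$ of $\alpha_n$ converging to $\ell$.

The $X_0$-length of $\alpha_n$ tends to infinity. So for large $n$ the points $\xi$ and
$\eta$ lie in one fundamental interval for the action of the stabilizer of $\ell_n$ on one
of the arcs bounded by its endpoints. This is a topological statement. In the metric $X_n$
it implies that the projections of $\xi$ and $\eta$ to $\ell_n$ are at most $B$ apart. By
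(Q2), the projections of $g\xi$ and $g\eta$ to $g\ell_n$ bound a segment $I_n$ of
$X_n$-length at most $B'=K^2B+c(K^2)$.

Every leaf of $\lambda$ is a limit of lifts of the $\alpha_n$. So, as $n\to\infty$,
arbitrarily many lifts of $\alpha_n$ cross $g\ell_n$ and have an endpoint in the arc from
$g\xi$ to $g\eta$. In the metric $X_n$, such a lift passes within distance
$\log(1+\sqrt2)$ of the projection of that endpoint to $g\ell_n$, and this projection lies
in $I_n$. By the collar lemma, distinct lifts of $\alpha_n$ are at least a distance
$w(B)>0$ apart. So their number is bounded in terms of $B$ and $B'$, a contradiction.

Thus every geodesic of $g(\lambda)$ is a leaf of $\lambda$ or a diagonal of a gap. A
diagonal is isolated in the set of all leaves and diagonals, whereas $g(\lambda)$ has no
isolated points. So $g(\lambda)\subset\lambda$. The same holds for $g^{-1}$.

\paragraph{Step 2: Finitely many cosets.} Suppose that $\Gamma'h\Gamma$ contains maps
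$h_1,h_2,\ldots$ in distinct cosets $\Gamma'h_i$. Each is $K$-quasisymmetric from $X_n$ to
$X_n'$ for all $n$. Since $X_0'$ is compact, (Q1) lets us assume that $h_i$ converges
uniformly to a homeomorphism. The maps $h_i^{-1}h_{i+1}$ preserve $\lambda$, by Step~1, and
they converge to the identity. This contradicts Corollary~\ref{CorDiscrete}.

So $\Gamma\cap h^{-1}\Gamma'h$ has finite index in $\Gamma$. Being a closed surface group,
it also has finite index in $h^{-1}\Gamma'h$.
\end{proof}

\subsection{Singular \solv\ spaces}

A Teichm\"uller geodesic $\gamma$ is given by a singular flat metric $dx^2+dy^2$ on $S$,
with transverse measured foliations $|dx|$ and $|dy|$. We normalize the area to be
$|\chi(S)|$, a choice that is compatible with finite covers. The \emph{singular \solv\
space} $\Sigma_\gamma$ is $\wt S\times\R$ with the metric
$$e^{2t}dx^2+e^{-2t}dy^2+dt^2 .$$
Its \emph{fibers} are the planes $\wt S\times t$. A quasi-isometry is \emph{fiber
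respecting} if it takes each fiber to within a uniform Hausdorff distance of a fiber. The
geodesic is \emph{cobounded} if it projects to a precompact subset of moduli space.

Let $\gamma$ be cobounded. Then the fiber at time $t$ is uniformly and equivariantly
quasi-isometric to the hyperbolic plane of $\gamma(t)$. The two foliations are minimal,
filling and uniquely ergodic, by Masur \cite{Masur}.

The foliations can be recovered from short curves. If $t_n\to+\infty$ and $\alpha_n$ has
bounded length in $\gamma(t_n)$, then the $|dx|$-measure of $\alpha_n$ is $O(e^{-t_n})$. So
no Hausdorff limit of the $\alpha_n$ crosses the ending lamination determined by $|dx|$,
and every such limit contains it. The same holds for $|dy|$ when $t_n\to-\infty$.

\begin{proof}[Proof of Theorem~\ref{ThmSolv}]
Let $\Phi\from\Sigma_\gamma\to\Sigma_{\gamma'}$ be a fiber respecting quasi-isometry. It
takes the fiber at time $t$ close to the fiber at some time $\tau(t)$, and $\tau$ is a
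quasi-isometry of $\R$. The fibers are uniformly properly embedded, so $\Phi$ induces
uniform quasi-isometries between fibers with their own metrics. Vertical projection between
two fibers moves points a finite distance. Hence these quasi-isometries all have the same
boundary map $h\from\bdy\Gamma\to\bdy\Gamma'$, and $h$ is uniformly quasisymmetric from
$\gamma(t)$ to $\gamma'(\tau(t))$. A subsequence of the points $\gamma(n)$ tends to an
ending lamination. By Theorem~\ref{ThmSequence}, $h$ is a commensuration.

Pass to the finite covers determined by $h$, and identify them by a homeomorphism inducing
$h$, replacing $S'$ by its mirror image if necessary. The \solv\ spaces do not change, and
the lifted geodesics are cobounded. So we may assume that $S=S'$ and that $h$ is the
identity.

Now $\gamma(t)$ and $\gamma'(\tau(t))$ are a bounded distance apart in $\T(S)$, by the
Douady--Earle extension \cite{DouadyEarle}. So a curve of bounded length in one has bounded
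length in the other. Letting $t\to\pm\infty$, we find that $\gamma$ and $\gamma'$ have the
same pair of ending laminations. By unique ergodicity they have the same pair of projective
measured foliations. A flat metric is determined by its two measured foliations
\cite{GardinerMasur}, and the two areas are equal. So $\gamma'$ is $\gamma$ up to a
translation and a possible reversal of time. This gives an equivariant isometry
$\Psi\from\Sigma_\gamma\to\Sigma_{\gamma'}$ that takes fibers to fibers and has boundary
map $h$.

Composing with $\Psi^{-1}$, we may assume that $\gamma'=\gamma$. Then
$|\tau(t)-t|=d(\gamma(t),\gamma(\tau(t)))$ is bounded. So $\Phi$ is uniformly close to a
map that preserves each fiber. On each fiber this map is a uniform quasi-isometry whose
boundary map is the identity, and it therefore moves points a uniformly bounded distance.
\end{proof}

\end{document}
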